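\documentclass[10pt, reqno, a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,bm,a4wide}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathsf{E}}
\renewcommand{\P}{\mathsf{P}}
\newcommand{\R}{\mathsf{R}}
\newcommand{\N}{\mathsf{N}}
\newcommand{\Z}{\mathsf{Z}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\He}{\mathrm{He}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\title[Exponential mixing of flows driven by a Hermite process]{On the exponential mixing of incompressible flows driven by a Hermite process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is proved that a volume-preserving flow driven by a Hermite process of any order $k\in\N$ and any Hurst parameter $H\in(1/2,1)$ almost surely mixes exponentially fast, uniformly in the diffusivity, and has a positive Lyapunov exponent. The only assumption is that the driving vector fields can steer any pair of distinct points to any other such pair.
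\end{abstract}

\keywords{Hermite process, fractional Brownian motion, stochastic flow, exponential mixing, Lyapunov exponent.}
\subjclass[2020]{60G22; 37A25; 37H15}

\maketitle

\section{Introduction}

The decay of correlations is the usual measure of how well an incompressible flow stirs a quantity that it carries. Let $M$ be a closed Riemannian manifold with normalized volume $\mu$ and let $(\varphi_t)_{t\geq0}$ be a random flow of $\mu$-preserving diffeomorphisms of $M$. The flow is \emph{almost surely exponentially mixing} if there are a number $\gamma>0$ and a finite random variable $C$ such that
\begin{equation}\label{eq:mixing}
 \left|\int_M (f\circ\varphi_t)\,h\,\d\mu\right|\leq Ce^{-\gamma t}\|f\|_{\mathcal H^1}\|h\|_{\mathcal H^1},\quad t\geq0,
\end{equation}
for all mean-zero functions $f,h$ in the Sobolev space $\mathcal H^1$. A closely related property, known as \emph{Lagrangian chaos}, is the exponential growth of the derivative $\D\varphi_t(x)$ at a typical point $x$.

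Both properties are well understood for flows generated by an equation
\begin{equation}\label{eq:intro}
 \d\varphi_t=V_0(\varphi_t)\,\d t+\sum_{i=1}^mV_i(\varphi_t)\,\d Z^i_t
\end{equation}
in which $Z$ is a Wiener process. Criteria for a positive Lyapunov exponent are given in \cite{Bax89}. Exponential mixing was proved by Dolgopyat, Kaloshin, and Koralov \cite{DKK04} under H\"ormander conditions on the motion of pairs of points and on the motion of tangent directions. Their theorem has since been extended to velocity fields that solve the stochastic Navier--Stokes equations \cite{BBP22,CR24}, to estimates that are uniform in the molecular diffusivity \cite{BBP21,GY25}, and to compositions of independent random maps \cite{BCG23,DD25}; see also \cite{CDG24}. In all these works the velocity is white in time, Markov, or renewed independently at each step, and the proofs depend on this.

Velocity fields with long memory are modeled by taking for $Z$ a fractional Brownian motion (abbr.\ FBM) with Hurst parameter $H>1/2$; for transport noise of fractional type see \cite{FR23,LS26}. The FBM is the first member of the family of Hermite processes (abbr.\ HP), which are the scaling limits of nonlinear functions of strongly dependent Gaussian sequences \cite{Tud13}. The HPs of order $k\geq2$ are not Gaussian. For such drivers there is no Markov generator, the correlations of the noise are not integrable, and already for $k=2$ the Girsanov theorem fails \cite{CKM24}. Recent work on equations driven by an HP has addressed the existence of densities at a fixed time \cite{LNN26}. Whether the flow \eqref{eq:intro} mixes exponentially, or even has a positive Lyapunov exponent, has to our knowledge been open for every HP, the FBM included.

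We answer both questions affirmatively for all $k\in\N$ and $H\in(1/2,1)$. We assume only that the vector fields $V_1,\ldots,V_m$ can move any pair of distinct points to any other. In particular, nothing is assumed about tangent directions, so the result also removes a hypothesis of \cite{DKK04} in the Wiener case.

The starting point is an idea of \v Coupek, K\v r\'i\v z, and Svoboda \cite[Lemma A.3 and Step 3.2 of the proof of Theorem 3.1]{CKS25}. They expand a divergence integral with respect to an HP into $k+1$ terms, and they recognize the $\ell$th term as an integral with respect to an HP of order $k-\ell$ with the larger Hurst parameter
\begin{equation}\label{eq:Hl}
 H_\ell:=H\left(1-\frac{\ell}{k}\right)+\frac{\ell}{k}.
\end{equation}
They conclude that only the term $\ell=0$ contributes to the $1/H$-variation. We use the opposite end of this expansion. If the underlying Gaussian noise is perturbed by a bump of width $\tau$ and height $\tau^{-1/k}$, then the $\ell$th term has size $\tau^{H_\ell-\ell/k}$, and only the deterministic term $\ell=k$ survives as $\tau\to0$. This exhibits inside the HP a sequence of independent kicks along the fields $V_i$. Given the rest of the noise, a positive proportion of the kicks contract the mean-zero functions on $M\times M$ in $L^2$. Everything else that the noise does is an isometry of this space, so its memory cannot undo the contraction.

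Several other ingredients have predecessors. The passage from pairs of points to almost sure mixing is taken from \cite{DKK04}. The use of $L^2$ spectral gaps to obtain Lyapunov exponents goes back to \cite{Fur63,Vir79} and was applied to non-identically distributed matrices in \cite{Gol22}. Related $L^2$ inequalities for the Kraichnan model appear in \cite{Row24}. The alternative between invariant subspaces and invariant conformal structures in Lemma \ref{lem:nomeasure} is that of \cite{Fur63,Bax89}. Perturbations of fractional noise that are localized in time were used in \cite{Hai05} to construct couplings.

\emph{Organization of the article.} Section \ref{sec:prelim} introduces the processes and the flows. Section \ref{sec:main} contains the main result, Theorem \ref{thm:main}, the decomposition of the HP, and the proof of the theorem. The two deterministic lemmas used in that proof are in Appendix \ref{sec:app}.

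\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions and notation}
The manifold $M$ is smooth, compact, connected, without boundary, and of dimension $d\geq2$. The space $M^{(2)}:=\{(x,y)\in M\times M\mid x\neq y\}$ is then connected. We write $\mathbb PM$ for the bundle of lines in $TM$, $\mathrm{Exp}$ for the Riemannian exponential, and $e^{V}$ for the time-one map of a vector field $V$. The notation $A\lesssim B$ means $A\leq cB$ with an inessential constant $c$.

Let $(e_j)_{j\geq1}$ be an orthonormal basis of the mean-zero functions in $L^2(\mu)$ that consists of eigenfunctions of $-\Delta$, with eigenvalues $\lambda_j>0$. For $s\in\R$, the Sobolev space $\mathcal H^s$ of mean-zero functions has the norm $\|f\|_{\mathcal H^s}^2:=\sum_j\lambda_j^s\langle f,e_j\rangle^2$.

A diffeomorphism $g$ of $M$ acts on $M\times M$ by $g(x,y):=(gx,gy)$. We set $\mu_2:=\mu\otimes\mu$ and $U_gF:=F\circ g$. If $g$ preserves $\mu$, then $U_g$ is an isometry of the space $L^2_0$ of mean-zero functions in $L^2(\mu_2)$. Norms of averages of the operators $U_g$ are always operator norms on $L^2_0$.

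\subsection{Hermite processes}
Let $k\in\N$, $H\in(1/2,1)$, and $\vartheta:=2(1-H)/k$. Let $W$ be a white noise on $\R$ with multiple Wiener--It\^o integrals $I_j$; see \cite{NP12}. The functions $\rho_u(x):=(u-x)_+^{-(1+\vartheta)/2}$ satisfy $\int\rho_u\rho_v\,\d x=c|u-v|^{-\vartheta}$. For a bounded measurable function $f$ with compact support, define
\[
 J_0(f):=\int f(u)\,\d u,\qquad J_j(f):=I_j\left(\int f(u)\rho_u^{\otimes j}\,\d u\right),\quad 1\leq j\leq k.
\]
Then $J_{k-\ell}(f)$ is the Wiener integral of $f$ with respect to an HP of order $k-\ell$ with Hurst parameter \eqref{eq:Hl}. The isometry of multiple integrals and the equivalence of moments on a Wiener chaos give
\begin{equation}\label{eq:Jbound}
 \|J_{k-\ell}(f\bm 1_{[s,t]})\|_{L^q(\Omega)}\lesssim\|f\|_\infty(t-s)^{H_\ell},\quad 0\leq\ell\leq k,\quad 1\leq q<\infty.
\end{equation}
The \emph{HP of order $k$ with Hurst parameter $H$} is the continuous version of $Z_t:=J_k(\bm 1_{[0,t]})$. We omit the usual normalizing constant because it can be absorbed in the vector fields. An $m$-dimensional HP has $m$ independent components of this form. We also admit the case $k=1$, $H=1/2$, in which $J_1(f):=W(f)$ and $Z$ is a Wiener process.

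In all cases $J_1(f)=W(Lf)$, where $L$ is a Fourier multiplier whose symbol has modulus $c|\lambda|^{-(1-\vartheta)/2}$ with $c>0$. If $H=1/2$, then $\vartheta=1$ and $L$ is the identity.

We need the following approximation. Let $\xi^\epsilon_u:=\epsilon^{-1}J_1(\bm 1_{[u,u+\epsilon]})$ and let $v_\epsilon$ be its variance. Let $\He_j(\,\cdot\,;v)$ be the monic Hermite polynomials for the variance $v$. If the functions $f_\epsilon$ are uniformly bounded, are supported in a fixed interval, and converge pointwise to $f$, then
\begin{equation}\label{eq:approx}
 \int f_\epsilon(u)\He_j(\xi_u^\epsilon;v_\epsilon)\,\d u\quad\xrightarrow[\epsilon\to0]{L^2(\Omega)}\quad J_j(f),\qquad 0\leq j\leq k.
\end{equation}
Indeed, for $H>1/2$ the left-hand side is the multiple integral obtained by replacing $\rho_u$ with its average $\rho_u^\epsilon$ over $[u,u+\epsilon]$. The products $\int\rho_u^\epsilon\rho_v^\epsilon$ and $\int\rho_u^\epsilon\rho_v$ converge to $c|u-v|^{-\vartheta}$ and are bounded by a multiple of this function. Since $j\vartheta<1$, dominated convergence applies. For $H=1/2$, the claim follows from the convergence of the averaged functions in $L^2(\R)$.

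\subsection{Flows}\label{sec:flows}
Fix $\alpha'\in(1/2,H)$ if $H>1/2$, and $\alpha'=3/4$ if $H=1/2$. Fix also $\alpha\in(1/3,1/2)$ with $\alpha+\alpha'>1$. By a \emph{driver} we mean a linear image of a pair $(a,w)$, where $a$ is a random $\alpha'$-H\"older path and $w$ is a multidimensional Wiener process. We use the following facts from \cite[Chapters 9--11 and 13]{FV10}, applied after embedding $M$ in a Euclidean space.
\begin{itemize}
\item[(F1)] A driver $y$ lifts to a geometric $\alpha$-H\"older rough path $\mathbf y$ by Stratonovich and Young integration. The lift depends continuously on $a$ and on the Stratonovich lift of $w$. It is almost surely the limit of the lifts of the dyadic piecewise linear interpolations of $y$, and so it is a measurable function of $y$.
\item[(F2)] An equation on $M$ with smooth vector fields that is driven by $\mathbf y$ generates a flow of diffeomorphisms $\varphi_{s,t}$. If the fields depend smoothly on a parameter from a compact cube, then $\varphi_{s,t}$, as a function of the parameter and the initial point, depends continuously on $\mathbf y$ in the $C^1$ topology.
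\item[(F3)] We have $\sup_x\dist(\varphi_{s,t}x,x)\lesssim\|\mathbf y\|_\alpha|t-s|^\alpha$, where $\|\cdot\|_\alpha$ is the homogeneous H\"older norm.
\end{itemize}
By (F1) and (F2), the flow preserves $\mu$ if the vector fields are divergence-free.

Let $V_0,\ldots,V_m$ and $\tilde V_1,\ldots,\tilde V_{m'}$ be smooth divergence-free vector fields on $M$. Let $Z$ be an $m$-dimensional HP and let $\beta$ be an independent $m'$-dimensional Wiener process. For $\kappa\in[0,1]$, we denote by $\varphi^\kappa_{s,t}$ the flow of
\begin{equation}\label{eq:flow}
 \d X_t=V_0(X_t)\,\d t+\sum_{i=1}^mV_i(X_t)\,\d Z_t^i+\sqrt\kappa\sum_{j=1}^{m'}\tilde V_j(X_t)\circ\d\beta_t^j,
\end{equation}
and we set $\varphi_t^\kappa:=\varphi_{0,t}^\kappa$. The last term models molecular diffusion. For $\kappa=0$ and $H>1/2$, this is the Young equation \eqref{eq:intro}.

Let $G$ be the group generated by the maps $e^{tV_i}$ with $t\in\R$ and $1\leq i\leq m$. Our assumption is the following:
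\begin{itemize}
\item[(A)] The group $G$ acts transitively on $M^{(2)}$.
\end{itemize}
By the Chow--Rashevskii theorem, (A) holds if the fields $(V_i(x),V_i(y))$, $1\leq i\leq m$, satisfy the H\"ormander condition on $M^{(2)}$. This is the two-point condition of \cite{DKK04}.

\begin{remark}
On $M=(\R/2\pi\Z)^2$, assumption (A) holds for the four shears $\sin x_2\,\partial_1$, $\cos x_2\,\partial_1$, $\sin x_1\,\partial_2$, and $\cos x_1\,\partial_2$. If $x_2\neq y_2$, the first two shears can give $x_1-y_1$ any value, and the same is true with the coordinates exchanged. Hence every pair can be moved to one with $x-y=(\pi/2,\pi/2)$. For such a pair, the vectors $(\sin x_j,\cos x_j)$ and $(\sin y_j,\cos y_j)$ are linearly independent for $j=1,2$. The two points can therefore be translated together in either coordinate direction.
\end{remark}

\section{Exponential mixing of the flow driven by an HP}\label{sec:main}

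Throughout this section, either $k\in\N$ and $H\in(1/2,1)$, or $k=1$ and $H=1/2$.

\begin{theorem}\label{thm:main}
Assume {\rm(A)}. There is a deterministic $\gamma>0$ such that the following statements hold for every $\kappa\in[0,1]$.
\begin{itemize}
\item[(i)] There is a finite random variable $C_\kappa$ such that, almost surely,
\[
 \left|\int_M(f\circ\varphi_t^\kappa)\,h\,\d\mu\right|\leq C_\kappa e^{-\gamma t}\|f\|_{\mathcal H^1}\|h\|_{\mathcal H^1}
\]
for all $t\geq0$ and $f,h\in\mathcal H^1$. Moreover, $\sup_{\kappa\in[0,1]}\P(\E[C_\kappa\mid Z]>u)\to0$ as $u\to\infty$.
\item[(ii)] Almost surely, for almost every $(x,v)\in TM$,
\[
 \liminf_{n\to\infty}\frac1n\log|\D\varphi_n^\kappa(x)v|\geq\gamma.
\]
\end{itemize}
\end{theorem}

\begin{remark}
The function $\theta_t:=\E[\theta_0\circ(\varphi_t^\kappa)^{-1}\mid Z]$ is the Lagrangian solution of the advection--diffusion equation with velocity $V_0+\sum_iV_i\dot Z^i$ and diffusion operator $\frac\kappa2\sum_j\tilde V_j^2$. Part (i) gives
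\[
 \|\theta_t\|_{\mathcal H^{-1}}\leq\E[C_\kappa\mid Z]\,e^{-\gamma t}\|\theta_0\|_{\mathcal H^1},
\]
with a rate that does not depend on $\kappa$ and with prefactors that are tight in $\kappa$. We make no claim about the moments of these prefactors, and we do not treat the FBM with $H<1/2$.
\end{remark}

The proof begins with a decomposition of the noise. Fix a non-negative function $b\in C_c^\infty((0,1))$ with $\int b^k=1$.

\begin{lemma}\label{lem:kicks}
For every $\tau\in(0,1)$ there is $\sigma\in(0,\tau]$ with the following property. The process $Z$ can be constructed from an $m$-dimensional white noise $W'$ and an independent sequence $(\zeta_n)_{n\in\Z}$ of independent $N(0,\sigma^2\mathrm{Id}_m)$ vectors in such a way that
\begin{equation}\label{eq:kicks}
 Z_{n+t}^i-Z_n^i=\sum_{\ell=0}^k\binom k\ell(\zeta_n^i)^\ell\,Y_n^{i,\ell}(t),\quad t\in[0,1],\quad n\geq0,
\end{equation}
where the processes $Y_n=(Y_n^{i,\ell})_{i,\ell}$ are drivers that satisfy the following:
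\begin{itemize}
\item[(a)] $Y_n$ is a measurable function of the shifted noise $W'(n+\bullet)$, and this function does not depend on $n$.
\item[(b)] For $\ell\geq1$, $Y_n^{i,\ell}$ is constant on $[\tau,1]$. Moreover, $Y_n^{i,k}(\tau t)=\int_0^tb(u)^k\,\d u$ for $t\in[0,1]$.
\item[(c)] For $\ell<k$, the $\alpha'$-H\"older norm of $Y_0^{i,\ell}(\tau\,\bullet)$ on $[0,1]$ tends to zero in probability as $\tau\to0$. If $H=1/2$, this holds with $Y_0^{i,0}-Z^i$ in place of $Y_0^{i,0}$.
\end{itemize}
\end{lemma}

\begin{proof}
The components are constructed independently, so we omit the index $i$. Let
\[
 b_n(u):=\tau^{-1/k}b((u-n)/\tau),\quad n\in\Z.
\]
Define $\psi_n\in L^2(\R)$ by dividing the Fourier transform of $b_n$ by the complex conjugate of the symbol of $L$. Then $\langle Lf,\psi_n\rangle=\langle f,b_n\rangle$ and $\psi_n=\psi_0(\bullet-n)$. The functions $b_n$ have disjoint supports and $|\lambda|^{1-\vartheta}\leq1+\lambda^2$, so that
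\[
 \Big\|\sum_nc_n\psi_n\Big\|_{L^2}^2\lesssim\Big\|\sum_nc_nb_n\Big\|_{L^2}^2+\Big\|\sum_nc_nb_n'\Big\|_{L^2}^2=\left(\|b_0\|_{L^2}^2+\|b_0'\|_{L^2}^2\right)\sum_nc_n^2.
\]
We can thus choose $\sigma\in(0,\tau]$ such that the operator $S:\ell^2(\Z)\to L^2(\R)$, $Sc:=\sigma\sum_nc_n\psi_n$, has norm at most one. Set
\[
 \bar W(f):=W'\big((\mathrm{Id}-SS^*)^{1/2}f\big),\qquad W(f):=\bar W(f)+\sum_n\zeta_n\langle f,\psi_n\rangle.
\]
The variance of $W(f)$ is $\|f\|_{L^2}^2$. Hence $W$ is a white noise, and we build $Z$ from it.

Let $\bar\xi_u^\epsilon:=\epsilon^{-1}\bar W(L\bm 1_{[u,u+\epsilon]})$ and $b_n^\epsilon(u):=\epsilon^{-1}\int_u^{u+\epsilon}b_n$. For all sufficiently small $\epsilon$, we have
\begin{equation}\label{eq:xi}
 \xi_u^\epsilon=\bar\xi_u^\epsilon+\zeta_nb_n^\epsilon(u),\quad u\in[n,n+1].
\end{equation}
For $0\leq\ell\leq k$ and $t\in[0,1]$, define
\begin{equation}\label{eq:Y}
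 A_n^\ell(t):=J_{k-\ell}\big(b_n^\ell\bm 1_{[n,n+t]}\big),\qquad Y_n^\ell(t):=\sum_{r=\ell}^k\binom{k-\ell}{r-\ell}(-\zeta_n)^{r-\ell}A_n^r(t),
\end{equation}
where $b_n^\ell$ is the $\ell$th power of $b_n$ and $b_n^0:=1$. The sum for $\ell=0$ is the expansion of \cite{CKS25}, with the Malliavin derivatives of the integrand replaced by tensor powers of $\zeta_n\psi_n$.

Recall the identity
\begin{equation}\label{eq:appell}
 \He_j(x+y;v)=\sum_{r=0}^j\binom jry^r\He_{j-r}(x;v).
\end{equation}
Applying it with $x=\xi_u^\epsilon$ and $y=-\zeta_nb_n^\epsilon(u)$, and using \eqref{eq:approx} and \eqref{eq:xi}, we obtain
\begin{equation}\label{eq:Ylimit}
 \int_n^{n+t}b_n^\epsilon(u)^\ell\,\He_{k-\ell}(\bar\xi_u^\epsilon;v_\epsilon)\,\d u\quad\xrightarrow[\epsilon\to0]{\P}\quad Y_n^\ell(t).
\end{equation}
The left-hand side depends only on $W'$, and $SS^*$ commutes with integer translations. This proves (a). If we instead apply \eqref{eq:appell} with $j=k$, $x=\bar\xi_u^\epsilon$, and $y=\zeta_nb_n^\epsilon(u)$, then \eqref{eq:approx} and \eqref{eq:Ylimit} give \eqref{eq:kicks}. Property (b) is immediate from \eqref{eq:Y}.

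Suppose that $H>1/2$. By \eqref{eq:Jbound} and the Kolmogorov criterion, the processes $A_n^\ell$ have $\alpha'$-H\"older versions, so $Y_n$ is a driver. For $s,t\in[0,1]$, we also have
\[
 \|A_0^\ell(\tau t)-A_0^\ell(\tau s)\|_{L^q(\Omega)}\lesssim\tau^{H_\ell-\ell/k}|t-s|^{H_\ell}\leq\tau^{H(1-\ell/k)}|t-s|^H.
\]
Hence the $\alpha'$-H\"older norm of $A_0^\ell(\tau\,\bullet)$ tends to zero in probability if $\ell<k$. The path $A_0^k(\tau\,\bullet)$ is smooth and does not depend on $\tau$. In $Y_0^\ell$ with $\ell<k$ it is multiplied by a positive power of $\zeta_0$, and $\zeta_0\to0$ in probability because $\sigma\leq\tau$. This proves (c). If $H=1/2$, then $Y_n^0=Z_{n+\bullet}-Z_n-\zeta_nA_n^1$, and the same conclusions are immediate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The statement concerns only the law of $(Z,\beta)$. We may therefore use the construction of Lemma \ref{lem:kicks}, with $\beta$ independent of $(W',\zeta)$. Let $\mathcal E$ be the $\sigma$-algebra generated by $W'$. Conditioning on $\mathcal E$ means integrating over $\zeta$ and $\beta$. Set $Q:=[0,1]^m$ and
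\begin{equation}\label{eq:Psi}
 \Psi_\zeta:=e^{\sum_{i=1}^m(\zeta^i)^kV_i},\quad\zeta\in Q,
\end{equation}
and let $\varepsilon$ be the constant from Lemma \ref{lem:gap}.

\textit{Step 1.}\quad We choose $\tau$ first. Let $\mathbf y_n$ be the lift of the driver
\[
 t\mapsto\big(\tau t,\ Y_n(\tau t),\ \beta_{n+\tau t}-\beta_n\big),\quad t\in[0,1].
\]
For $\zeta\in\R^m$, let $\Phi_{n,\zeta}$ be the time-one map of the equation driven by $\mathbf y_n$ whose vector fields are, in the corresponding order, $V_0$, $\binom k\ell(\zeta^i)^\ell V_i$, and $\sqrt\kappa\tilde V_j$. By \eqref{eq:kicks} and Lemma \ref{lem:kicks}(b), we have
\begin{equation}\label{eq:block}
 \varphi_{n,n+1}^\kappa=\Theta_n\circ\Phi_{n,\zeta_n},\qquad\Theta_n:=\varphi_{n+\tau,n+1}^\kappa.
\end{equation}
Both $\Theta_n$ and the family $(\Phi_{n,\zeta})_\zeta$ depend only on $W'$ and on the increments of $\beta$ over $[n,n+1]$.

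Let $\mathbf y_*$ be the lift of the smooth path whose components with index $(i,k)$ equal $\int_0^\bullet b^k$ and whose other components vanish. The time-one map for this driver is $\Psi_\zeta$. By (F2), with $(\zeta,\sqrt\kappa)$ as the parameter, there is a neighborhood $\mathcal O$ of $\mathbf y_*$, independent of $\tau$ and $\kappa$, such that
\begin{equation}\label{eq:close}
 \mathbf y_n\in\mathcal O\quad\Longrightarrow\quad\dist_{C^1(Q\times M)}(\Phi_n,\Psi)<\varepsilon.
\end{equation}
By Lemma \ref{lem:kicks}(b) and (c), Brownian scaling, and (F1), we have $\mathbf y_0\to\mathbf y_*$ in probability as $\tau\to0$. We fix $\tau$ so that $\P(\mathbf y_0\in\mathcal O)>1/2$, and we define
\[
 \Gamma_n:=\{\P(\mathbf y_n\in\mathcal O\mid\mathcal E)\geq1/2\}.
\]
These events do not depend on $\kappa$, and $\P(\Gamma_0)>0$. By Lemma \ref{lem:kicks}(a), they are the translates of $\Gamma_0$ under the unit shift of $W'$, which is ergodic. The Birkhoff theorem gives
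\begin{equation}\label{eq:birkhoff}
 N_n:=\sum_{j=0}^{n-1}\bm 1_{\Gamma_j}=n\P(\Gamma_0)+o(n)\quad\text{a.s.}
\end{equation}

\textit{Step 2.}\quad We show that there are a deterministic $\gamma_0>0$ and a finite $\mathcal E$-measurable random variable $K$, both independent of $\kappa$, such that
\begin{equation}\label{eq:twopoint}
 \big\|\E[U_{\varphi_t^\kappa}\mid\mathcal E]\big\|\leq Ke^{-\gamma_0t},\quad t\geq0.
\end{equation}
Let $P_n:=\E[U_{\varphi^\kappa_{n,n+1}}\mid\mathcal E]$. This operator is an average of isometries, so $\|P_n\|\leq1$. Let $p$ be the density of $\zeta_n$ and let $p_0:=\min_Qp>0$. By \eqref{eq:block},
\[
 P_n=\E\left[\left(\int_{\R^m}U_{\Phi_{n,\zeta}}\,p(\zeta)\,\d\zeta\right)U_{\Theta_n}\,\Big|\,\mathcal E\right].
\]
Write $p=p_0\bm 1_Q+(p-p_0\bm 1_Q)$. If $\mathbf y_n\in\mathcal O$, then \eqref{eq:close} and Lemma \ref{lem:gap} show that the integral over $\zeta$ has norm at most $p_0(1-\varepsilon)+(1-p_0)$. Consequently,
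\[
 \|P_n\|\leq1-p_0\varepsilon/2\quad\text{on }\Gamma_n.
\]

Given $\mathcal E$, the flows over distinct intervals $[j,j+1]$ are independent. For $n=\lfloor t\rfloor$, we therefore have
\[
 \E[U_{\varphi_t^\kappa}\mid\mathcal E]=P_0P_1\cdots P_{n-1}\,\E[U_{\varphi_{n,t}^\kappa}\mid\mathcal E].
\]
The norm of this operator is at most $(1-p_0\varepsilon/2)^{N_n}$. Now \eqref{eq:twopoint} follows from \eqref{eq:birkhoff}.

\textit{Step 3.}\quad We prove (i). Let $s:=d+1$, so that $\mathcal H^s$ embeds in $C^1(M)$ and $\sum_j\lambda_j^{-s}<\infty$. Let $R_t$ be the norm of the bilinear form $(f,h)\mapsto\int(f\circ\varphi_t^\kappa)h\,\d\mu$ on $\mathcal H^s\times\mathcal H^s$. We have
\[
 R_t^2\leq\sum_{i,j\geq1}\lambda_i^{-s}\lambda_j^{-s}\langle e_i\circ\varphi_t^\kappa,e_j\rangle^2
 =\sum_{i,j\geq1}\lambda_i^{-s}\lambda_j^{-s}\big\langle U_{\varphi_t^\kappa}(e_i\otimes e_i),e_j\otimes e_j\big\rangle.
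\]
The functions $e_i\otimes e_i$ are unit vectors in $L_0^2$. Hence \eqref{eq:twopoint} gives
\begin{equation}\label{eq:R}
 \E[R_t\mid\mathcal E]\lesssim K^{1/2}e^{-\gamma_0t/2},\quad t\geq0.
\end{equation}

Let $\Lambda_n$ be the homogeneous $\alpha$-H\"older norm of the lift of $(t,Z_t,\beta_t)$ on $[n,n+1]$. Its expectation is finite and does not depend on $n$. By (F3), we have $|R_t-R_{t'}|\lesssim\Lambda_n|t-t'|^\alpha$ for $t,t'\in[n,n+1]$, uniformly in $\kappa$. With $q_n:=\lceil e^{\gamma_0n/4}\rceil$, it follows that
\[
 \sup_{t\in[n,n+1]}R_t\lesssim\sum_{j=0}^{q_n-1}R_{n+j/q_n}+\Lambda_nq_n^{-\alpha}.
\]
Set $\gamma_1:=\alpha\gamma_0/8$ and $C_\kappa:=1+\sup_{t\geq0}e^{\gamma_1t}R_t$. By \eqref{eq:R},
\[
 \E[C_\kappa\mid\mathcal E]\lesssim1+\sum_{n\geq0}\left(K^{1/2}e^{(\gamma_1-\gamma_0/4)n}+\E[\Lambda_n\mid\mathcal E]\,e^{-\gamma_1n}\right)=:K'.
\]
The random variable $K'$ is almost surely finite and does not depend on $\kappa$. In particular, $C_\kappa$ is almost surely finite. The variable $\E[C_\kappa\mid Z]$ is obtained by integrating over $\beta$, so its conditional expectation given $\mathcal E$ equals $\E[C_\kappa\mid\mathcal E]$. The conditional Markov inequality then yields
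\[
 \sup_{\kappa\in[0,1]}\P(\E[C_\kappa\mid Z]>u)\lesssim\E\min\{1,K'/u\}\xrightarrow[u\to\infty]{}0.
\]
Finally, the bilinear form has norm at most one on $\mathcal H^0\times\mathcal H^0$. By interpolation, its norm on $\mathcal H^1\times\mathcal H^1$ is at most $R_t^{1/s}\leq C_\kappa e^{-\gamma_1t/s}$. This proves (i) for any $\gamma\leq\gamma_1/s$.

\textit{Step 4.}\quad We prove (ii). Let $B_r:=\{(x,y)\mid\dist(x,y)<r\}$ and $a_r:=\mu_2(B_r)$, so that $a_r\sim cr^d$ as $r\to0$. Fix $n\in\N$ and $\eta>0$. Applying \eqref{eq:twopoint} to the mean-zero parts of $\bm 1_{B_{\eta r}}$ and $\bm 1_{B_r}$, we obtain
\[
 \E\big[\mu_2\{z\in B_r\mid\varphi_n^\kappa z\in B_{\eta r}\}\,\big|\,\mathcal E\big]\leq a_ra_{\eta r}+Ke^{-\gamma_0n}\sqrt{a_ra_{\eta r}}.
\]
Parametrize $B_r$ by $(x,v)\mapsto(x,\mathrm{Exp}_x(rv))$ with $|v|<1$. In these coordinates, the density of $a_r^{-1}\mu_2$ with respect to the normalized volume $\mathsf m$ of the unit ball bundle tends to one uniformly. If $|\D\varphi_n^\kappa(x)v|<\eta$, then $\varphi_n^\kappa(x,\mathrm{Exp}_x(rv))\in B_{\eta r}$ for all small $r$. We divide by $a_r$, let $r\to0$, and use the Fatou lemma to get
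\[
 \E\big[\mathsf m\{(x,v)\mid|\D\varphi_n^\kappa(x)v|<\eta\}\,\big|\,\mathcal E\big]\leq Ke^{-\gamma_0n}\eta^{d/2}.
\]
For $\eta=e^{\gamma_0n/d}$, the right-hand side is summable in $n$. By the Borel--Cantelli lemma, almost surely and for $\mathsf m$-almost every $(x,v)$, we have $|\D\varphi_n^\kappa(x)v|\geq e^{\gamma_0n/d}$ for all large $n$. Since the derivative is linear in $v$, the theorem holds with $\gamma:=\min\{\gamma_1/s,\gamma_0/d\}$.
\end{proof}

\appendix

\section{Auxiliary lemmas}\label{sec:app}

Both lemmas below are deterministic, and (A) is assumed in both.

\subsection{An auxiliary lemma on tangent directions}

The following lemma is the reason why no hypothesis on tangent directions is needed.

\begin{lemma}\label{lem:nomeasure}
There is no probability measure on $\mathbb PM$ that is invariant under $\D g$ for every $g\in G$.
\end{lemma}

\begin{proof}
Suppose that $\nu$ is such a measure, and let $\pi:\mathbb PM\to M$ be the projection.

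\emph{Step 1.}\quad We construct smooth families in $G$. By (A), the group $G$ is transitive on $M$. For a given $x$, the manifold $M$ is thus covered by the images of the countably many maps $t\mapsto e^{t_1V_{i_1}}\cdots e^{t_rV_{i_r}}x$. By the Sard theorem, one of these maps is a submersion at some point. After translating the parameter and composing with a fixed element of $G$, we obtain a smooth family in $G$ that equals the identity at $t=0$ and whose evaluation at $x$ is a submersion there. The same then holds for the evaluation at points near $x$.

By compactness, a composition of finitely many such families gives a smooth family $(g_t)_{t\in\R^N}$ in $G$ and a number $\delta>0$ such that $g_0=\mathrm{id}$ and $t\mapsto g_tx$ is a submersion on $\{|t|<\delta\}$ for every $x\in M$. In particular, for every $x$ there is a smooth family $y\mapsto h_y\in G$, defined near $x$, with $h_x=\mathrm{id}$ and $h_yx=y$. We call it a local section.

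\emph{Step 2.}\quad We disintegrate $\nu$ continuously. Let $\chi$ be a smooth probability density with compact support in $\{|t|<\delta\}$. For $F\in C(\mathbb PM)$, invariance and the coarea formula give
\[
 \nu(F)=\int\nu(\d v)\int\chi(t)F(\D g_tv)\,\d t=\int_M\nu_y(F)\,\mu(\d y),
\]
where
\[
 \nu_y(F):=\int\nu(\d v)\int_{\{t\,\mid\,g_t\pi v=y\}}\frac{\chi(t)F(\D g_tv)}{\mathcal J(t,\pi v)}\,\mathcal S(\d t).
\]
Here $\mathcal S$ is the surface measure and $\mathcal J(t,x)>0$ is the coarea Jacobian of $t\mapsto g_tx$ with respect to $\mu$. The finite measure $\nu_y$ is carried by the fibre over $y$ and depends weakly continuously on $y$. A continuous disintegration with respect to $\mu$ is unique, and $G$ preserves both $\mu$ and $\nu$. Therefore,
\begin{equation}\label{eq:equivariant}
 (\D g)_*\nu_y=\nu_{gy}\quad\text{for all }g\in G\text{ and }y\in M.
\end{equation}
By transitivity, no $\nu_y$ is zero.

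\emph{Step 3.}\quad We construct an invariant distribution. Fix $x\in M$, and let $E\subseteq T_xM$ be a subspace of the least possible dimension $r$ with $\nu_x(\mathbb PE)>0$. Two distinct subspaces of dimension $r$ meet in a $\nu_x$-null set, so only finitely many of them have the same mass as $E$. By \eqref{eq:equivariant}, the orbit
\[
 \tilde M:=\{(gx,\D g(x)E)\mid g\in G\}
\]
in the Grassmann bundle has finitely many points over each point of $M$. The local sections show that $\tilde M$ is a smooth finite covering of $M$. It is connected because $G$ is generated by flows.

The manifold $\tilde M$ carries a smooth distribution $\mathcal D$ whose value at $(y,E')$ is the lift of $E'$. The group $G$ acts transitively on $\tilde M$ and preserves $\mathcal D$. Hence the brackets of sections of $\mathcal D$ of length at most $j$ span a distribution $\mathcal D^j$ of constant rank. For large $j$, these distributions coincide with an integrable distribution $\mathcal D^\infty$.

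Suppose that the rank of $\mathcal D^\infty$ is less than $d$. Project to $M$ the leaves through the finitely many points over $x$. The resulting set is $\mu$-null, contains points other than $x$, and is invariant under the stabilizer of $x$ in $G$. This contradicts (A), by which the stabilizer is transitive on $M\setminus\{x\}$. Thus $\mathcal D$ is bracket-generating.

\emph{Step 4.}\quad We construct an invariant distance. Let $\mathcal L$ be the group of the maps $\D g(x)$, where $g\in G$ fixes $(x,E)$. It preserves the restriction of $\nu_x$ to $\mathbb PE$, and this restriction gives no mass to proper subspaces of $E$. For $A\in\mathcal L$, let $c(A):=|\det(A|_E)|^{1/r}$.

The group of the maps $c(A)^{-1}A|_E$ is bounded. Otherwise, a sequence of these maps, divided by their norms, would converge to a non-zero singular map. Its kernel would have no mass, so the restricted measure would be carried by its image, which is impossible. Hence there is an inner product on $E$ for which every $c(A)^{-1}A|_E$ is orthogonal.

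Iterated brackets define $\mathcal L$-equivariant linear surjections $E^{\otimes j}\to\mathcal D^j/\mathcal D^{j-1}$ at the point $(x,E)$, where $\mathcal D^0:=\{0\}$. All eigenvalues of $A$ on the $j$th quotient therefore have modulus $c(A)^j$. It follows that $|\det A|$ is a positive power of $c(A)$. Since $G$ preserves volume, $c(A)=1$.

The inner product on $E$ is thus invariant under $\mathcal L$. Transporting it by $G$ gives a $G$-invariant metric on $\mathcal D$, which is smooth by the local sections. By the Chow--Rashevskii theorem \cite[Chapter 2]{Mon02}, the associated sub-Riemannian distance on $\tilde M$ is finite and induces the manifold topology. For $y,z\in M$, let $\varrho(y,z)$ be the least distance between a lift of $y$ and a lift of $z$. The function $\varrho$ is $G$-invariant, is positive on $M^{(2)}$, and tends to zero as $z\to y$. It is therefore not constant on $M^{(2)}$, which contradicts (A).
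\end{proof}

\subsection{An auxiliary lemma on the spectral gap}

Recall that $Q=[0,1]^m$ and that $\Psi$ is defined by \eqref{eq:Psi}. The next lemma gives a spectral gap that is stable under perturbations of $\Psi$. Distances in $C^1$ are measured through a fixed embedding of $M$.

\begin{lemma}\label{lem:gap}
There is $\varepsilon\in(0,1)$ with the following property. If $\Phi\in C^1(Q\times M,M)$, every $\Phi_\zeta$ is a $\mu$-preserving diffeomorphism, and $\dist_{C^1(Q\times M)}(\Phi,\Psi)<\varepsilon$, then
\[
 \left\|\int_QU_{\Phi_\zeta}\,\d\zeta\right\|\leq1-\varepsilon.
\]
\end{lemma}

\begin{proof}
Suppose that the claim is false. Then there are families $\Phi^n\to\Psi$ in $C^1$ and unit vectors $F_n\in L_0^2$ such that $\|\int_QF_n\circ\Phi_\zeta^n\,\d\zeta\|\to1$. Consequently,
\[
 \int_Q\int_Q\|F_n\circ\Phi_\zeta^n-F_n\circ\Phi_{\zeta'}^n\|^2\,\d\zeta\,\d\zeta'=2-2\left\|\int_QF_n\circ\Phi_\zeta^n\,\d\zeta\right\|^2\xrightarrow[n\to\infty]{}0.
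\]
For $r\in\N$ and $w=(\zeta_1,\zeta_1',\ldots,\zeta_r,\zeta_r')\in Q^{2r}$, set
\[
 g_w^n:=\Phi_{\zeta_1}^n\circ(\Phi_{\zeta_1'}^n)^{-1}\circ\cdots\circ\Phi_{\zeta_r}^n\circ(\Phi_{\zeta_r'}^n)^{-1},
\]
and define $g_w$ in the same way from $\Psi$. Then $g^n\to g$ in $C^1(Q^{2r}\times M)$. All these maps preserve $\mu_2$, so the triangle inequality gives
\begin{equation}\label{eq:almostinv}
 \int_{Q^{2r}}\|F_n\circ g_w^n-F_n\|^2\,\d w\xrightarrow[n\to\infty]{}0\quad\text{for every }r\in\N.
\end{equation}
The maps $\Psi_\zeta\circ\Psi_{\zeta'}^{-1}$ include $e^{tV_i}$ for $|t|\leq1$ and $1\leq i\leq m$. Hence every element of $G$ equals $g_w$ for some $r$ and $w$. Passing to a subsequence, we may assume that $F_n$ converges weakly to some $F\in L_0^2$.

\emph{Step 1.}\quad We show that $F_n\to0$ in $L^2$ on every compact subset of $M^{(2)}$. Fix $z_0\in M^{(2)}$. By (A), the images of the smooth maps $Q^{2r}\ni w\mapsto g_wz_0$, $r\in\N$, cover $M^{(2)}$. By the Sard theorem, one of these maps is a submersion at some point $w_0$. Since this is an open condition, we may take $w_0$ in the interior of $Q^{2r}$.

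Choose $2d$ coordinates of $w$ in which the derivative at $w_0$ is invertible. Apply the inverse function theorem in these coordinates and integrate over the others. The neighborhoods and constants in that theorem are stable under small $C^1$ perturbations. We obtain open sets $O\ni z_0$ and $O'\ni g_{w_0}z_0$ and a constant $c>0$ such that, for all large $n$ and all $z\in O$, the image of the Lebesgue measure under $w\mapsto g_w^nz$ dominates $c\,\mu_2|_{O'}$. By \eqref{eq:almostinv},
\[
 \int_O\int_{O'}|F_n(z')-F_n(z)|^2\,\mu_2(\d z')\,\mu_2(\d z)\xrightarrow[n\to\infty]{}0.
\]
The averages of $F_n$ over $O'$ converge, by weak convergence. Hence $F_n$ converges in $L^2(O)$ to a constant. It follows that $F$ is locally constant on the connected space $M^{(2)}$. Since $F$ has mean zero, $F=0$, and the claim follows.

\emph{Step 2.}\quad By Step 1, the probability measures $F_n^2\mu_2$ concentrate on the diagonal. For distinct points $x,y$ that are closer than the injectivity radius, let $\omega(x,y)\in\mathbb PM$ be the line spanned by $\mathrm{Exp}_x^{-1}y$. Extend $\omega$ measurably to $M\times M$. Along a subsequence, the images of $F_n^2\mu_2$ under $\omega$ converge weakly to a probability measure $\nu$ on the compact space $\mathbb PM$.

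Let $\chi\in C(\mathbb PM)$ and $w\in Q^{2r}$. Since $g_w^n$ preserves $\mu_2$, we have
\[
 \left|\int\chi(\omega(g_w^nz))F_n(z)^2\,\mu_2(\d z)-\int\chi(\omega(z))F_n(z)^2\,\mu_2(\d z)\right|\leq2\|\chi\|_\infty\|F_n\circ g_w^n-F_n\|.
\]
Because $g_w^n\to g_w$ in $C^1$, the difference $\chi(\omega(g_w^nz))-\chi(\D g_w\,\omega(z))$ tends to zero uniformly as $n\to\infty$ and $z$ approaches the diagonal. Therefore,
\[
 |\nu(\chi\circ\D g_w)-\nu(\chi)|\leq2\|\chi\|_\infty\liminf_{n\to\infty}\|F_n\circ g_w^n-F_n\|.
\]
By \eqref{eq:almostinv} and the Fatou lemma, the right-hand side vanishes for almost every $w$. The left-hand side is continuous in $w$, so it vanishes for every $w$. Thus $\nu$ is invariant under $G$, which contradicts Lemma \ref{lem:nomeasure}.
\end{proof}

\end{document}
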